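\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.2cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Ang}{\operatorname{Ang}}
\newcommand{\supp}{\operatorname{supp}}

\title[A smooth closing lemma for trapped orbits]{A Smooth Closing Lemma for Trapped Orbits of Area-preserving Maps of the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a $C^\infty$-closing lemma for area-preserving maps of the plane, where the area is infinite and orbits can escape. Consider the orbits trapped in a region bounded by arcs of the stable and unstable manifolds of a saddle. If an open set meets them in positive area, then a $C^\infty$-small perturbation creates a periodic orbit which passes through the open set and stays near the region. As a consequence, for a generic area-preserving map near a conservative H\'enon map with a saddle, almost every point of the plane either escapes to infinity or is a limit of periodic points. The main tool is a PFH Weyl law in which area is replaced by an arbitrary bounded invariant density. We apply it to the area of the orbits which are not trapped.
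\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
Let $\omega$ be the standard area form on $\R^2=\mathbb{C}$, and write $|A|$ for the area of a set $A$. Let $\Diff(\R^2,\omega)$ be the group of diffeomorphisms preserving $\omega$. We give it the strong $C^\infty$-topology, in which it is a Baire space \cite{Hirsch}. The plane is a punctured sphere of infinite area, so Poincar\'e recurrence is not available. Whole open sets may escape to infinity, and the closing problem concerns the orbits which remain.

Let $P$ be a hyperbolic periodic orbit of $f\in\Diff(\R^2,\omega)$. For each $p\in P$, choose a compact arc in $W^s(p)$ and a compact arc in $W^u(p)$, both containing $p$ and possibly reduced to it. Let $T^s$ and $T^u$ be the unions of the stable and of the unstable arcs. We call $T=T^s\cup T^u$ a \emph{trellis} if it is connected and
\[
f(T^s)\subset T^s,\qquad f^{-1}(T^u)\subset T^u .
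\]
No transversality is required. The components of $\R^2\setminus T$ are the \emph{faces}. A \emph{zone} is the union $N$ of $T$ and any collection of bounded faces. It is compact, and its \emph{trapped set} is
\[
\Lambda(f,N)=\bigcap_{n\in\Z}f^n(N).
\]
The basic examples are the resonance zones of transport theory \cite{MMP,Easton}.

\subsection{Statements of results}
We write $\varphi_H^t$ for the flow of a Hamiltonian $H$.

\begin{thm}[Closing lemma for trapped orbits]\label{main}
Let $N$ be a zone of $f\in\Diff(\R^2,\omega)$, with trellis $T$ and saddle orbit $P$. Let $H$ be a smooth function with compact support in $N\setminus T$ such that
\[
\int_{\Lambda(f,N)}H\,\omega>0 .
\]
Then for every $\delta>0$ there is $t\in[0,\delta]$ such that $f\circ\varphi_H^t$ has an orbit which is contained in $N$, meets $\supp H$, and is either periodic or homoclinic to $P$.
\end{thm}

\begin{cor}\label{closing}
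Let $U$ be an open set with $|U\cap\Lambda(f,N)|>0$, and let $N'$ be a neighborhood of $N$. There are arbitrarily $C^\infty$-small Hamiltonian diffeomorphisms $\varphi$, compactly supported in $U$, such that $f\circ\varphi$ has a non-degenerate periodic orbit which meets $U$ and is contained in $N'$.
\end{cor}

\begin{thm}[Generic density theorem]\label{generic}
For a generic $f\in\Diff(\R^2,\omega)$, almost every point which is trapped in some zone of $f$ lies in the closure of the set of periodic points.
\end{thm}

Near the conservative H\'enon map, a single zone traps all bounded orbits. This gives a statement about the whole plane.

\begin{thm}\label{henon}
Let $k>-1$. The H\'enon map $(x,y)\mapsto(y,\,y^2-k-x)$ has a neighborhood $\mathcal U$ in $\Diff(\R^2,\omega)$ with the following property. For a generic $g\in\mathcal U$, almost every point of $\R^2$ either tends to infinity in both directions of time, or lies in the closure of the set of periodic points of $g$.
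\end{thm}

The range $k>-1$ is the one in which the H\'enon map has a saddle fixed point.

The conservative $C^1$-closing lemma is due to Pugh and Robinson \cite{PR}. In the $C^\infty$-topology, Irie \cite{Irie} found that an asymptotic formula for spectral invariants forces periodic orbits to appear under a positive perturbation. Asaoka and Irie \cite{AI} deduced the closing lemma for Hamiltonian diffeomorphisms of closed surfaces. Periodic Floer homology (PFH) then gave it for all area-preserving maps of closed surfaces \cite{CGPZ,EH,CGPPZ}, and led to generic equidistribution \cite{Prasad,PP}. See \cite{IrieSurvey,CEP} for recent developments. Zhou \cite{Zhou} carried the closing lemma over to punctured surfaces, and his paper is our starting point.

All of these smooth results assume that the total area or volume is finite. One can cut off a map of the plane at a large radius and apply them. But they then produce periodic orbits in every open set, even in one which escapes under the true map, and such orbits exist only because of the cut-off. Zhou's theorem does apply to the components of the interior of the set of bounded orbits when that set is compact, since they are periodic discs of finite area. Katok's theorem \cite{Katok} applies to orbits with non-zero Lyapunov exponents. Neither covers a nowhere dense trapped set of positive area with zero exponents. To our knowledge, Theorem \ref{main} is the first smooth closing lemma which does.

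Our results fall short of the full general density theorem in two ways. They concern almost every trapped point, and we do not prove that periodic points are generically dense in a part of the non-wandering set which has zero area. They also require the orbit to be enclosed by a trellis, which we verify for all bounded orbits only in the setting of Theorem \ref{henon}.

\subsection{The PFH Weyl law for bounded invariant densities}
Zhou proposed to extend the PFH Weyl law to area-preserving homeomorphisms. We need an extension in which the map stays smooth and the measure becomes rough. For a compactly supported Hamiltonian diffeomorphism and an invariant probability measure $m$ with bounded, compactly supported density, we define spectral invariants $c_d$. Modulo $\Z$, each of them is the linking number of $m$ with a collection of periodic orbits, and $c_d/d$ converges to half the self-linking number of $m$ (Theorem \ref{weyl}).

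The interpretation of the Calabi invariant as a self-linking number is due to Fathi \cite{Fathi}; see also Gambaudo and Ghys \cite{GG}. Relations between action and linking are studied in \cite{BHS}, and helicity for non-smooth flows in \cite{ES}.

\subsection{Proof outline}
We cut off $f$ outside a large disc $B$ and suppose that Theorem \ref{main} fails. Let $\mu_t$ be the area measure on the trapped set of the perturbed map, and $\sigma_t$ the area measure on the rest of $B$.

Since no homoclinic orbit in $N$ feels the perturbation, the area of the set of points with a given finite itinerary does not depend on $t$. This is a form of the lobe area formula of MacKay, Meiss and Percival \cite{MMP}. We deduce that the linking numbers of $\mu_t$ with itself and with $\sigma_t$ are constant, and that its linking numbers with periodic orbits lie in a fixed null set. So, although $\sigma_t$ may depend on $t$ very irregularly, its spectral invariants are monotone under perturbations of one sign.

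We then replace $H$ by a non-positive Hamiltonian which has the same flow near the trapped set. By the Weyl law, the self-linking number of $\sigma_t$ cannot increase. A direct computation shows that it does increase, at a rate close to $2\int H\,d\mu_0$.

\subsection{Outline}
Section 2 contains background on linking numbers and spectral invariants, and some consequences of Sard's theorem. The Weyl law is proved in Section 3, and the invariance of the linking numbers in Section 4. In Section 5 we prove Theorem \ref{main} and Corollary \ref{closing}. Section 6 contains the proofs of Theorems \ref{generic} and \ref{henon}.

\section{Preliminaries}

\subsection{Isotopies and linking numbers}
By an \emph{isotopy} we mean the flow $\phi=(\phi^\theta)_{\theta\in\R}$ of a smooth, compactly supported vector field $X_\theta$ on $\R^2$ which is $1$-periodic in $\theta$. It is generated by a Hamiltonian $K$ if $\omega(X_\theta,\cdot)=dK_\theta$. Put $F=\phi^1$.

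For $x\ne y$, let $\Ang_F(x,y)$ be the variation of $\frac1{2\pi}\arg(\phi^\theta x-\phi^\theta y)$ over $\theta\in[0,1]$. This function is continuous, symmetric and bounded. It depends only on $F$, because $F$ determines it modulo $\Z$ and it vanishes when $x$ and $y$ are both far away.

A \emph{density} for $\phi$ is a finite $F$-invariant measure $m=\rho_0\omega$ with $\rho_0$ bounded. If $\nu$ is any finite invariant measure, the \emph{linking number} of $\nu$ and $m$ is
\[
\cL_F(\nu,m)=\iint \Ang_F(x,y)\,d\nu(x)\,dm(y).
\]
It is unchanged when $F$, $\nu$ and $m$ are transported by an orientation-preserving diffeomorphism, since $\Ang_F$ then changes by a coboundary.

An \emph{orbit set} $\cO$ is a finite sum of periodic orbits with positive integer multiplicities. We regard it both as a measure, whose total mass is the \emph{degree} of $\cO$, and as a union of closed trajectories in $\R/\Z\times\R^2$.

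\subsubsection{The linking form}
Write $\phi^\theta_*m=\rho_\theta\omega$ and $J=\rho X$. Define a continuous one-form on $\R/\Z\times\R^2$ by
\[
\beta_{(\theta,z)}=\frac1{2\pi}\int_{w\in\R^2}\operatorname{Im}\frac{\rho_\theta(w)\,dz-J_\theta(w)\,d\theta}{z-w}\;\omega(w).
\]
It is linear in $(\rho,J)$. H\"older's inequality gives
\begin{equation}\label{holder}
\|\beta\|_{C^0}\le C\sup_\theta\big(\|(\rho_\theta,J_\theta)\|_{L^1}+\|(\rho_\theta,J_\theta)\|_{L^3}\big).
\end{equation}
Let $z:\R/q\Z\to\R^2$ be a smooth loop, viewed as a closed curve in $\R/\Z\times\R^2$. Let $w_z(y)$ be the variation of $\frac1{2\pi}\arg(z(\theta)-\phi^\theta y)$ over $[0,q]$. By Fubini's theorem,
\begin{equation}\label{fubini}
\int_z\beta=\int w_z\,dm,\qquad \cL_F(\cO,m)=\int_\cO\beta,\qquad \cL_F(m,m)=\int\beta(\partial_\theta+X)\,\rho\,d\theta\wedge\omega .
\end{equation}
Where $\rho$ is smooth, $d\beta=\rho\,\iota_{\partial_\theta+X}(d\theta\wedge\omega)$. In particular, $d\beta$ annihilates $\partial_\theta+X$.

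\subsubsection{Action and the Calabi invariant}
Suppose that $m$ is the restriction of $\omega$ to an open round disc $B$, or that $B=\R^2$ and $m$ is a smooth area form of finite area with bounded density. Let $\lambda$ be a primitive of this area form. Let $\phi$ be generated, with respect to it, by a Hamiltonian $K$ with compact support in $B$.

On $\R/\Z\times B$, the forms $\beta$ and $\lambda+K\,d\theta$ have the same differential. Both have zero integral over constant loops near the end of $B$, so they differ by an exact form. This gives the classical formulas \cite{Fathi,GG}
\begin{equation}\label{fathi}
\cL_F(\nu,m)=\int\!\!\int_0^1(\lambda(X)+K)(\theta,\phi^\theta x)\,d\theta\,d\nu(x),\qquad
\cL_F(m,m)=2\int_0^1\!\!\int K_\theta\,dm\,d\theta .
\end{equation}

\subsection{PFH spectral invariants}
Let $\omega_*=\rho_*\omega$ be an area form of total area one on the sphere $S^2=\R^2\cup\{\infty\}$. The following statement is all that we use from Floer theory.

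\begin{thm}[\cite{CGHS1,CGHS2,CGPZ,EH}]\label{pfh}
To each compactly supported diffeomorphism $F$ of $\R^2$ preserving $\omega_*$, one can assign numbers $c_d(F)$, $d\ge1$, such that:
\begin{itemize}
\item $c_d$ is continuous along smooth paths of maps with support in a fixed compact set;
\item $c_d(F)\in\cL_F(\cO,\omega_*)+\Z$ for some orbit set $\cO$ of degree $d$;
\item $c_d(F)/d\to\frac12\cL_F(\omega_*,\omega_*)$ as $d\to\infty$.
\end{itemize}
\end{thm}

Here $c_d(F)$ is the degree $d$ PFH spectral invariant of any Hamiltonian on $S^2$ which generates $F$ and vanishes near $\infty$, normalized by $c_d(\mathrm{id})=0$. The first two items are Hofer continuity and spectrality \cite{CGHS1,CGHS2}. The third is the Weyl law, \cite[Theorem 1.5]{CGPZ} or \cite[Theorem 8.1]{EH}. We have rewritten the action and the Calabi invariant using \eqref{fathi}.

\subsection{Consequences of Sard's theorem}
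Call $E\subset\R$ \emph{thin} if it is contained in the set of critical values of a smooth function on a countable disjoint union of finite-dimensional manifolds. Thin sets have measure zero. Countable sets are thin, and so are multiples, finite sums and countable unions of thin sets.

\begin{lem}\label{thin}
If $m$ is a density for $\phi$, then the numbers $\cL_F(\cO,m)$, as $\cO$ ranges over all orbit sets, form a thin set.
\end{lem}

\begin{proof}
Fix $q\geq1$. It suffices to show that the values of $u(x)=\int\Ang_{F^q}(x,y)\,dm(y)$ at the fixed points of $F^q$ form a thin set.

Let $c$ be a smooth arc joining two fixed points $x,x'$. Let $v(c,y)$ be the variation of $\frac1{2\pi}\arg(\cdot-y)$ along $c$. Then
\[
\Ang_{F^q}(x',y)-\Ang_{F^q}(x,y)=v(F^qc,F^qy)-v(c,y).
\]
Since $m$ is invariant, $u(x')-u(x)$ is the integral against $m$ of the winding number of the loop $F^qc-c$. The straight homotopy from $c$ to $F^qc$ therefore gives
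\begin{equation}\label{flat}
|u(x')-u(x)|\le C\operatorname{length}(c)\,\max_c|F^q-\mathrm{id}|.
\end{equation}

At each fixed point, either $F^q-\mathrm{id}$ vanishes to infinite order, or some partial derivative of one of its components vanishes and has non-zero differential. The points of the second kind lie on countably many compact embedded arcs. On such an arc, each zero of the restriction of $F^q-\mathrm{id}$ is isolated or of infinite order.

Apply \eqref{flat} to straight segments in the first case and to subarcs in the second. We find that the fixed point set is a countable union of compact sets, on each of which $|u(x')-u(x)|\le C_j|x'-x|^j$ for every $j$. By Whitney's extension theorem \cite{Whitney}, the restriction of $u$ to such a set extends to a smooth function for which every point of the set is critical.
\end{proof}

The proof of the next lemma follows the usual proof of Sard's theorem \cite{Milnor}.

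\begin{lem}\label{sard}
Let $a,\tau$ be smooth functions on a manifold $Y$, and let $Z\subset Y$. Suppose that at each point of $Z$ we have $da=s\,d\tau$ for some $s<0$, and that
\[
(\tau(y')-\tau(y))\,(a(y')-a(y))\ge0\qquad\text{for all }y,y'\in Z.
\]
Then $a(Z)$ has measure zero.
\end{lem}

\begin{proof}
We use induction on $\dim Y$, the case of dimension zero being clear. Points of $Z$ where $d\tau=0$ are critical for $a$, so Sard's theorem applies to them. Near any other point, take coordinates $(\tau,x)$ on a compact cube on which $\partial_\tau a<0$. We have $\partial_xa=0$ on $Z$.

The points of $Z$ where $\partial_xa$ does not vanish to infinite order lie on countably many hypersurfaces. The induction hypothesis applies to them. Let $y=(\tau,x)$ and $y'=(\tau',x')$ be two of the remaining points, ordered so that $\tau\le\tau'$ and $a(y)\le a(y')$. Then, for every $j$,
\[
0\le a(y')-a(y)\le a(\tau',x')-a(\tau',x)\le C_j|y'-y|^j .
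\]
Take $j>\dim Y$ and subdivide the cube. The image of these points under $a$ has measure zero.
\end{proof}

\begin{lem}[Monotonicity]\label{mono}
Let $\phi_t$, $t\in[0,\delta]$, be a smooth family of isotopies with vector fields $X_t$. Let $\beta_t$ be a smooth family of smooth one-forms on $\R/\Z\times\R^2$ such that $d\beta_t$ annihilates $\partial_\theta+X_t$. Let $E$ be thin, let $b\in\R$, and let $c:[0,\delta]\to\R$ be continuous. Suppose that for each $t$ there is an orbit set $\cO$ of $\phi_t^1$ with
\[
c(t)\in\int_\cO\beta_t+E\qquad\text{and}\qquad\int_\cO\partial_t\beta_t\le b .
\]
Then $c(\delta)\le c(0)+b\delta$.
\end{lem}

\begin{proof}
Let $A_n(t,x)$ be the integral of $\beta_t$ over the trajectory of $x$ during the time $[0,n]$, closed up by a straight segment. If $\phi^n_t(x)=x$, then $dA_n=(\int\partial_t\beta_t)\,dt$ at $(t,x)$, where the integral is over the closed trajectory.

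Let $e$ be a smooth function whose critical values contain $E$. Suppose that $c(\delta)-b'\delta>c(0)$ for some $b'>b$. Consider the countably many smooth functions
\[
a(t,x_1,\dots,x_l,y)=\sum_{i=1}^lA_{n_i}(t,x_i)+e(y)-b't .
\]
For $v\in(c(0),c(\delta)-b'\delta)$, let $t(v)$ be the first time at which $c(t)-b't=v$. It is increasing in $v$. By hypothesis, one of the functions $a$ takes the value $v$ at a point where $t=t(v)$ and $da=s\,dt$ with $s\le b-b'<0$. By Lemma \ref{sard}, the set of such $v$ has measure zero. This is a contradiction.
\end{proof}

\section{The PFH Weyl law for bounded invariant densities}

\subsection{Formulation}
Fix an open round disc $B$. A pair $(\phi,m)$ is \emph{admissible} if $\phi$ is generated by a Hamiltonian with compact support in $B$, and $m$ is a density for $\phi$ of mass one supported in $\overline B$. The density is allowed to vanish on any invariant set.

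\begin{thm}\label{weyl}
To each admissible pair one can assign numbers $c_d(\phi,m)$, $d\geq1$, with the following properties, where $F=\phi^1$.
\begin{enumerate}
\item If two pairs have linking forms $\beta,\beta'$ and their vector fields are bounded by $R$, then
\[
|c_d(\phi,m)-c_d(\phi',m')|\le d(1+R)\|\beta-\beta'\|_{C^0}.
\]
\item $c_d(\phi,m)\in\cL_F(\cO,m)+\Z$ for some orbit set $\cO$ of $F$ of degree $d$.
\item $c_d(\phi,m)/d\to\frac12\cL_F(m,m)$ as $d\to\infty$.
\end{enumerate}
\end{thm}

By (1) and \eqref{holder}, the function $t\mapsto c_d(\phi_t,m_t)$ is continuous whenever $\phi_t$ is a smooth family and the densities $m_t$ are uniformly bounded and continuous in $L^1$.

\subsection{Proof of Theorem \ref{weyl}}
Choose $\omega_*=\rho_*\omega$ so that $\rho_*$ is constant near $\overline B$.

\subsubsection{Smooth data}
A \emph{smooth datum} is a smooth pair $(\rho,J)$ on $\R/\Z\times\R^2$ such that
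\[
\rho>0,\qquad \int\rho_\theta\,\omega=1,\qquad \partial_\theta\rho+\operatorname{div}J=0,
\]
and such that, outside a compact set, $J=0$ and $\rho$ is a constant multiple of $\rho_*$. Smooth data form a convex set.

The vector field $X=J/\rho$ generates an isotopy whose time-one map $F$ preserves $\rho_0\omega$. This form extends to an area form on $S^2$. Moser's argument gives a diffeomorphism $\Psi$ of $S^2$ with $\Psi(\infty)=\infty$ and $\Psi^*(\rho_0\omega)=\omega_*$. We choose the primitives in that argument by a fixed linear operator, so that they vanish at $\infty$. Then $\Psi$ depends smoothly on parameters. Set
\[
c_d(\rho,J)=c_d(\Psi^{-1}F\Psi).
\]
Properties (2) and (3) hold for smooth data, by Theorem \ref{pfh} and the conjugation invariance of linking numbers.

To prove (1) for smooth data, join two of them by a segment. Along it $|X|\le R$, the invariant $c_d$ is continuous, and the linking form is $(1-t)\beta+t\beta'$. Every orbit set of degree $d$ satisfies
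\[
\Big|\int_\cO(\beta'-\beta)\Big|\le d(1+R)\|\beta-\beta'\|_{C^0}.
\]
Now apply Lemma \ref{mono} with $E=\Z$, once in each direction.

\subsubsection{Approximation}
Let $(\phi,m)$ be admissible, with associated $\rho$ and $X$. Let $k_\epsilon\ge0$ be a mollifier in the variables $(\theta,z)$, supported in a ball of radius $\epsilon$. Put
\[
\rho^\epsilon=(1-\epsilon)\,\rho*k_\epsilon+\epsilon\rho_*,\qquad
J^\epsilon=(1-\epsilon)\,(\rho X)*k_\epsilon+\epsilon\rho_*X .
\]
This is a smooth datum, because $X$ is divergence free and $\rho_*$ is constant on its support.

At each point, $X^\epsilon=J^\epsilon/\rho^\epsilon$ is a weighted average of values of $X$ at distance at most $\epsilon$. Hence $|X^\epsilon|\le\max|X|$, and $X^\epsilon\to X$ uniformly. The map $\theta\mapsto\rho_\theta$ is continuous into $L^1\cap L^3$. So $(\rho^\epsilon,J^\epsilon)\to(\rho,\rho X)$ in that norm, uniformly in $\theta$. By \eqref{holder}, the linking forms $\beta^\epsilon$ converge uniformly to $\beta$.

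\subsubsection{Passing to the limit}
By (1) for smooth data, $c_d(\rho^\epsilon,J^\epsilon)/d$ converges as $\epsilon\to0$, uniformly in $d$. Define $c_d(\phi,m)$ to be the limit of $c_d(\rho^\epsilon,J^\epsilon)$. Property (1) follows. The self-linking numbers converge by \eqref{fubini}, so uniformity in $d$ gives (3).

For (2), write $c_d(\rho^\epsilon,J^\epsilon)=\int_{\cO_\epsilon}\beta^\epsilon+n_\epsilon$ with $n_\epsilon\in\Z$. All points outside a fixed disc are stationary and contribute zero, so we may assume that the $\cO_\epsilon$ stay in a compact set. Along a subsequence, the $\cO_\epsilon$ converge in $C^1$ to an orbit set $\cO$ of $F$ of degree $d$, and the bounded integers $n_\epsilon$ are constant. Then $c_d(\phi,m)\in\int_\cO\beta+\Z$. \qed

\section{Rigidity of the trapped set}

\subsection{Setting}
Let $f,P,T,N,H$ be as in Theorem \ref{main}. Throughout this section we suppose that its conclusion fails for some $\delta>0$:
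\begin{equation}\label{star}
\begin{gathered}
\text{for $t\in[0,\delta]$, no orbit of $f\circ\varphi_H^t$ which lies in $N$ and meets $\supp H$}\\
\text{is periodic or homoclinic to $P$.}
\end{gathered}
\end{equation}

The Alexander trick joins $f$ to an affine map through area-preserving diffeomorphisms, so $f$ is the time-one map of a Hamiltonian flow. Cutting off, we get a Hamiltonian $K$, compactly supported in a round disc $B\supset N$, whose time-one map $F$ equals $f$ on $N$. We may assume that $K$ vanishes for $\theta\in[0,\frac12]$.

Choose $\eta(\theta)\ge0$ with support in $(0,\frac12)$ and integral one. Let $\phi_t$ be the isotopy generated by
\[
K_t=K+t\,\eta(\theta)H .
\]
Its time-one map is $F_t=F\circ\varphi_H^t$, which equals $f\circ\varphi_H^t$ on $N$. Since $\supp H$ misses $T$, we have $F_t(T^s)\subset T^s$ and $F_t^{-1}(T^u)\subset T^u$. Put
\[
\Lambda_t=\bigcap_{n\in\Z}F_t^n(N),\qquad \omega_B=\omega|_B,\qquad \mu_t=\omega|_{\Lambda_t},\qquad \sigma_t=\omega_B-\mu_t .
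\]
We write $\cL_t$ for $\cL_{F_t}$, and $\beta_t$ for the linking form of $(\phi_t,\mu_t)$. The set $\{(t,x):x\in\Lambda_t\}$ is compact.

By \eqref{star}, periodic orbits in $N$ avoid $\supp H$. So they and their trajectories are the same for all $t$. By \eqref{fathi}, for each of them
\begin{equation}\label{action}
\cL_t(\cO,\omega_B)\quad\text{is independent of }t .
\end{equation}

\subsection{Itineraries}
For faces $V_0,\dots,V_n$, define the \emph{cylinder}
\[
[V_0\dots V_n]_t=\{x: F_t^j(x)\in V_j\text{ for }0\le j\le n\}.
\]

\begin{lem}\label{transport}
For each $n\ge1$ there is a smooth path $h_t$ of area-preserving diffeomorphisms, supported in $B$, such that $h_0=\mathrm{id}$ and
\[
h_t([V_0\dots V_n]_0)=[V_0\dots V_n]_t\qquad\text{whenever }V_1,\dots,V_{n-1}\subset N .
\]
\end{lem}

\begin{proof}
Let $S_t=\sum_{j=0}^{n-1}H\circ F_t^j$. The chain rule gives $\partial_tF_t^n=DF_t^n\cdot X_{S_t}$. Thus $F_t^n(x(t))$ is constant along every flow line $x(t)$ of the time-dependent Hamiltonian $-S_t$.

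Among the pairs $(t,x)$ with $F_t^j(x)\in N$ for $0<j<n$, let $\Sigma^u$ consist of those with $x\in T^u$, and $\Sigma^s$ of those with $F_t^n(x)\in T^s$. Both sets are compact. If $(t,x)\in\Sigma^u\cap\Sigma^s$, then the orbit of $x$ lies in $N$ and converges to $P$ in both directions. By \eqref{star} it avoids $\supp H$, so $(t,x)\notin\supp S$.

Hence there is a smooth function $\zeta(t,x)$ equal to $1$ near $\Sigma^s\cap\supp S$ and to $0$ near $\Sigma^u\cap\supp S$. We have $\zeta S=S$ near $\Sigma^s$ and $\zeta S=0$ near $\Sigma^u$. Let $h_t$ be the flow of $-\zeta S$.

Let $x(t)$ be a flow line. The set $I$ of times at which $x(t)\in[V_0\dots V_n]_t$ is open in $[0,\delta]$. Suppose that $t_1\in\overline I\setminus I$. Then $F_{t_1}^j(x(t_1))$ lies in $N$ for $0<j<n$, and lies in $T$ for some $0\le j\le n$. By the invariance of $T^s$ and $T^u$, we get $(t_1,x(t_1))\in\Sigma^s\cup\Sigma^u$.

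In the first case, $F_t^n(x(t))$ is a constant point of $T^s$ for $t$ near $t_1$. In the second, $x(t)$ is a constant point of $T^u$ for $t$ near $t_1$. Both contradict $t_1\in\overline I$. So $I$ is empty or is all of $[0,\delta]$.
\end{proof}

Let $Z_n(t)$ be the set of points $x$ with $F_t^j(x)\in N\setminus T$ for $0\le j\le n$. Let
\[
Z_n=\{(t,x):x\in Z_n(t)\}.
\]
Bounded faces are simply connected, because $T$ is connected. So each component of $Z_n(t)$ is a component of a finite intersection of simply connected plane domains, and is simply connected. By Lemma \ref{transport}, $Z_n$ is homeomorphic to $[0,\delta]\times Z_n(0)$.

\begin{lem}\label{law}
Let $I\subset[0,\delta]$ be an interval, and let $\kappa$ be a continuous integer-valued function on the part of $Z_n$ over $I$. The distribution of $\kappa(t,\cdot)$ under $\mu_t$ does not depend on $t\in I$. Moreover, $M=|\Lambda_t|$ is constant, and the indicator function of $\Lambda_t$ is continuous in $t$ for the $L^1$-norm.
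\end{lem}

\begin{proof}
The trellis has zero area. By Poincar\'e recurrence, $\bigcap_lZ_l(t)$ therefore agrees with $\Lambda_t$ up to a null set. Hence
\[
\mu_t\{\kappa=j\}=\lim_{l\to\infty}\big|\{x\in Z_l(t):\kappa(t,x)=j\}\big| .
\]
For $l\ge n$, the path $h_t$ given by Lemma \ref{transport} for length $l$ preserves area, and $\kappa(t,h_t(x))$ is constant in $t$. So each term on the right is independent of $t$. Taking $\kappa=0$ shows that $|\Lambda_t|$ is constant.

For $t$ near $t_0$, the set $\Lambda_t$ lies in any prescribed neighborhood of $\Lambda_{t_0}$. Since the two sets have equal area, their symmetric difference is small.
\end{proof}

\subsection{Linking with loops}
We say that a smooth loop $z:\R/q\Z\to\R^2$ \emph{avoids} $\Lambda_t$ if $z(\theta)\notin\phi_t^\theta(\Lambda_t)$ for all $\theta$.

\begin{lem}\label{loops}
The number $\cL_t(P,\mu_t)$ is independent of $t$. The numbers $\int_z\beta_t$, where $t\in[0,\delta]$ and $z$ avoids $\Lambda_t$, form a countable set.
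\end{lem}

\begin{proof}
Let $I\subset[0,\delta]$ be a compact interval. Let $z$ be either the trajectory of $P$, or a loop which avoids $\Lambda_t$ for all $t\in I$. We claim that $\int_z\beta_t$ is constant on $I$.

There is $n\ge0$ such that
\[
z(\theta)\notin\phi_t^\theta\big(F_t^n(Z_{2n}(t))\big)\qquad\text{for }\theta\in[0,q],\ t\in I .
\]
In the first case we can take $n=0$, since $P\subset T$. In the second case $n$ exists by compactness. In both cases the function $w_z(t,\cdot)$ of \eqref{fubini} is essentially bounded on $\Lambda_t$.

The part of $Z_{2n}$ over $I$ has simply connected components. Choose on it a continuous branch $\alpha(t,x)$ of $\frac1{2\pi}\arg(z(0)-F_t^nx)$. For $l\geq1$, the function
\[
\kappa_l(t,x)=\sum_{i=0}^{l-1}w_z(t,F_t^{n+iq}x)-\alpha(t,F_t^{lq}x)+\alpha(t,x)
\]
is continuous and integer-valued on the part of $Z_{2n+lq}$ over $I$. By Lemma \ref{law}, its distribution under $\mu_t$ is independent of $t$.

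Since $\mu_t$ is invariant, the $\alpha$ terms divided by $l$ tend to zero in measure. So $\kappa_l/l$ converges in measure to a Birkhoff average of $w_z(t,\cdot)$. The distribution of this limit is independent of $t$. Hence so is its integral, which is $\int_z\beta_t$. This proves the claim and the first assertion.

Now let $z$ avoid $\Lambda_t$. Replacing $z$ by a $C^0$-close loop changes $w_z$ on $\Lambda_t$ by a coboundary, so it does not change $\int_z\beta_t$. We may thus take $z$ from a fixed countable family. It then avoids $\Lambda_s$ for all $s$ in an interval $I\ni t$, which we may also take from a fixed countable family. By the claim, each pair $(z,I)$ gives a single value.
\end{proof}

\subsection{Linking with the untrapped orbits}
We first need to bound some branches of the argument.

\begin{lem}\label{branch}
There is a bounded continuous branch $\alpha(x,p,y)$ of $\frac1{2\pi}\arg\frac{x-y}{p-y}$ on
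\[
(N\setminus T)\times P\times(\R^2\setminus N).
\]
\end{lem}

\begin{proof}
Let $V$ be a component of $S^2\setminus T$. It is simply connected. Let $\Phi$ be a M\"obius transformation whose zero and pole lie outside $V$, with the zero also off $T$. We show that the oscillation of a branch of $\arg\Phi$ on $V$ is bounded by a constant depending only on $T$.

Starting from a point of $V$, follow the circular arc on which $\arg\Phi$ is constant, towards the zero. It first leaves $V$ at a point of $T$, and this point determines the value of the branch. By the area formula, the length of the range of the branch is at most the total variation of $\arg\Phi$ along $T$. For each smooth arc of $T$, the total variation of $\arg(\cdot-y)$ is bounded in terms of the total curvature of the arc, uniformly in $y$. This gives the bound.

Now fix $p$, a face $V\subset N$, and a face $V'\not\subset N$. Add $\infty$ to $V'$ if it is unbounded. The product $V\times V'$ is simply connected, so a branch exists on it. Choose one which takes a value in $[0,1)$. The bound above applies in each of the variables $x$ and $y$, uniformly in $V$ and $V'$.
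\end{proof}

\begin{lem}\label{cross}
Let $\nu_t$ be either $\mu_t$ or the counting measure on a periodic orbit contained in $N$. Then $\cL_t(\nu_t,\sigma_t)$ is independent of $t$.
\end{lem}

\begin{proof}
For the orbit $P$, this follows from \eqref{action} and Lemma \ref{loops}. Any other periodic orbit avoids $T$, and so does $\mu_t$-almost every orbit. The mass of $\nu_t$ is constant. So, if $\pi$ is the uniform probability measure on $P$, it suffices to show that
\[
I(t)=\iiint\big(\Ang_{F_t}(x,y)-\Ang_{F_t}(p,y)\big)\,d\nu_t(x)\,d\pi(p)\,d\sigma_t(y)
\]
is constant.

Let $D=B\setminus N$, and let $D_n(t)$ be the set of points of $D$ whose first return time to $D$ under $F_t$ is $n$. Every orbit in $B\setminus\Lambda_t$ meets $D$. By Poincar\'e recurrence, the sets $F_t^j(D_n(t))$ with $0\le j<n$ partition $B\setminus\Lambda_t$ up to a null set. For $y\in D_n(t)$ and $x\in Z_n(t)$, put
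\[
\kappa_n(t,x,p,y)=\Ang_{F_t^n}(x,y)-\Ang_{F_t^n}(p,y)-\alpha(F_t^nx,F_t^np,F_t^ny)+\alpha(x,p,y),
\]
with $\alpha$ as in Lemma \ref{branch}. This function is continuous and integer-valued.

The first return map to $\{y\in D\}$ preserves $\nu_t\times\pi\times\omega|_D$, and $\alpha$ is bounded. So the $\alpha$ terms cancel after integration, and
\[
I(t)=\sum_{n\ge1}\int_{D_n(t)}\iint\kappa_n(t,x,p,y)\,d\nu_t(x)\,d\pi(p)\;\omega(y).
\]

Up to a null set, $D_n(t)$ is the intersection of $B$ with a union of cylinders of the kind in Lemma \ref{transport}. Substitute $y=h_t(y_0)$, with $y_0$ in the corresponding cylinders for $t=0$. For fixed $p$ and $y_0$, the function $\kappa_n(t,x,p,h_t(y_0))$ is continuous and integer-valued on $Z_n$. Its integral against $\nu_t$ is independent of $t$. This holds by Lemma \ref{law} if $\nu_t=\mu_t$, and by continuity if $\nu_t$ is a periodic orbit. So each term of the sum is constant.
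\end{proof}

\subsection{Conclusion}

\begin{prop}\label{rigid}
There is a thin set $E$, closed under addition, which contains $\int_z\beta_t$ whenever $t\in[0,\delta]$ and $z$ is either a closed trajectory of $\phi_t$ through $\Lambda_t$ or a loop avoiding $\Lambda_t$. Moreover, $\cL_t(\mu_t,\mu_t)$ and $\cL_t(\mu_t,\omega_B)$ are independent of $t$.
\end{prop}

\begin{proof}
For a periodic orbit $\cO\subset\Lambda_t$, equation \eqref{action} and Lemma \ref{cross} give
\[
\cL_t(\cO,\mu_t)=\cL_t(\cO,\omega_B)-\cL_t(\cO,\sigma_t)=\cL_0(\cO,\mu_0).
\]
These numbers form a thin set by Lemma \ref{thin}. Adjoin the countable set from Lemma \ref{loops}, and let $E$ consist of all finite sums.

We have $M>0$, since $\int H\,d\mu_0>0$. By Theorem \ref{weyl} and Lemma \ref{law}, the function $t\mapsto c_d(\phi_t,\mu_t/M)$ is continuous. Each closed trajectory of $\phi_t$ either passes through $\Lambda_t$ or avoids it. So this function takes values in the null set $M^{-1}E+\Z$, and is constant.

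Dividing by $d$ and letting $d\to\infty$, we see that $\cL_t(\mu_t,\mu_t)$ is constant. Finally,
\[
\cL_t(\mu_t,\omega_B)=\cL_t(\mu_t,\mu_t)+\cL_t(\mu_t,\sigma_t)
\]
is constant by Lemma \ref{cross}.
\end{proof}

\section{Proof of Theorem \ref{main}}

We assume \eqref{star}, keep the notation of Section 4, and derive a contradiction.

\subsection{A non-positive Hamiltonian}
Let $H_{\max}=\max H$. By hypothesis,
\[
\int_{\Lambda_0}(H-H_{\max})\,\omega>-H_{\max}M .
\]
Choose a smooth function $\chi:\R^2\to[0,1]$ which equals $1$ near $\Lambda_0$ and is supported in a small neighborhood of $\Lambda_0$ in $B$. If this neighborhood is small enough, then $G=\chi\,(H-H_{\max})$ satisfies
\begin{equation}\label{G}
G\le0,\qquad \int G\,\omega+H_{\max}M>0 .
\end{equation}
Let $\phi'_t$ be the isotopy generated by $K'_t=K+t\,\eta(\theta)G$. Write $F_t'$ for its time-one map and $\cL'_t$ for its linking numbers. Note that $\phi'_0=\phi_0$.

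After decreasing $\delta$, the sets $\varphi_H^s(\Lambda_t)$ with $0\le s\le t\le\delta$ lie in the interior of $\{\chi=1\}$. The points of $\Lambda_t$ then have the same trajectories under $\phi_t'$ and $\phi_t$, and along these trajectories
\begin{equation}\label{shift}
K'_t=K_t-t\,\eta(\theta)H_{\max}.
\end{equation}
In particular, $\mu_t$ and $\sigma_t$ are invariant under $F'_t$, and the linking form of $(\phi'_t,\mu_t)$ is again $\beta_t$.

\subsection{Application of Theorem \ref{weyl}}
The mass $M'=|B|-M$ of $\sigma_t$ is positive and constant. For each $d$, the function
\[
c(t)=M'\,c_d(\phi'_t,\sigma_t/M')
\]
is continuous, by Theorem \ref{weyl}(1) and Lemma \ref{law}. By Theorem \ref{weyl}(2), for each $t$ there is an orbit set $\cO$ of $F'_t$ with $c(t)\in\cL'_t(\cO,\sigma_t)+M'\Z$. By \eqref{fubini} and \eqref{fathi},
\[
\cL'_t(\cO,\sigma_t)=\int_\cO(\lambda+K'_t\,d\theta)-\int_\cO\beta_t .
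\]
Each closed trajectory of $\phi'_t$ is either a closed trajectory of $\phi_t$ through $\Lambda_t$ or a loop avoiding $\Lambda_t$. So $\int_\cO\beta_t\in E$ by Proposition \ref{rigid}.

The smooth forms $\lambda+K'_t\,d\theta$ have $t$-derivative $\eta G\,d\theta$, whose integral over every orbit set is non-positive. Lemma \ref{mono}, with the thin set $M'\Z-E$ and $b=0$, gives $c(\delta)\le c(0)$. Dividing by $d$ and using Theorem \ref{weyl}(3), we obtain
\begin{equation}\label{decrease}
\cL'_\delta(\sigma_\delta,\sigma_\delta)\le\cL_0(\sigma_0,\sigma_0).
\end{equation}

\subsection{Computing the self-linking number}
By \eqref{fathi}, \eqref{shift} and Proposition \ref{rigid},
\begin{align*}
\cL'_\delta(\omega_B,\omega_B)&=\cL_0(\omega_B,\omega_B)+2\delta\int G\,\omega,\\
\cL'_\delta(\mu_\delta,\omega_B)&=\cL_\delta(\mu_\delta,\omega_B)-\delta H_{\max}M=\cL_0(\mu_0,\omega_B)-\delta H_{\max}M,\\
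\cL'_\delta(\mu_\delta,\mu_\delta)&=\cL_\delta(\mu_\delta,\mu_\delta)=\cL_0(\mu_0,\mu_0).
\end{align*}
Expanding $\sigma_\delta=\omega_B-\mu_\delta$, we get
\[
\cL'_\delta(\sigma_\delta,\sigma_\delta)=\cL_0(\sigma_0,\sigma_0)+2\delta\Big(\int G\,\omega+H_{\max}M\Big).
\]
By \eqref{G}, this contradicts \eqref{decrease}. Theorem \ref{main} follows. \qed

\subsection{Proof of Corollary \ref{closing}}
The set $N\setminus T$ is open and $T$ has zero area. So there is $H\ge0$, with compact support in $U\cap(N\setminus T)$, to which Theorem \ref{main} applies.

If the resulting orbit is periodic, a further small perturbation near one of its points in $U$ makes it non-degenerate. If it is homoclinic, such a perturbation makes it transverse. The Birkhoff--Smale theorem then gives hyperbolic periodic orbits which pass arbitrarily near that point and stay in any given neighborhood of the closure of the homoclinic orbit. \qed

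\section{Proofs of Theorems \ref{generic} and \ref{henon}}

For a trellis $T$, let $\widehat T$ be the zone containing all its bounded faces.

\subsection{Proof of Theorem \ref{generic}}

\subsubsection{Semicontinuity}
For an integer $L\ge2$, call a trellis \emph{$L$-bounded} if:
\begin{itemize}
\item $P$ has period at most $L$ and lies in the closed disc of radius $L$;
\item the trace of the linearized return map of $P$ has absolute value at least $2+1/L$;
\item for all $n\ge0$, the sets $f^n(T^s)$ and $f^{-n}(T^u)$ lie within distance $L(1-1/L)^n$ of $P$.
\end{itemize}
Every trellis is $L$-bounded for large $L$. Let $A_L(f)$ be the union of the sets $\Lambda(f,\widehat T)$ over all $L$-bounded trellises. It lies in the closed disc of radius $2L$.

Suppose that $f_i\to f$ in $C^\infty_{\mathrm{loc}}$ and $x_i\to x$, where $x_i\in\Lambda(f_i,\widehat T_i)$ and the $T_i$ are $L$-bounded. Along a subsequence, the saddle orbits converge to a hyperbolic orbit $P$ of $f$, and their arcs converge in the Hausdorff metric. By the third condition, the limits are continua contained in fixed iterates of the local invariant manifolds of $P$. So they are arcs or points, and they form an $L$-bounded trellis $T$.

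A point in the unbounded face of $T$ has a neighborhood which lies in the unbounded face of $T_i$ for large $i$. Hence $x\in\Lambda(f,\widehat T)$. Thus $A_L(f)$ is compact and upper semicontinuous in $f$. It follows that $f\mapsto|A_L(f)\cap\overline U|$ is upper semicontinuous for every disc $U$.

\subsubsection{The Baire argument}
Let $U$ be an open disc with rational center and radius. Let $\mathcal G(U,L,j)$ be the set of $f$ which either have a non-degenerate periodic point in $U$, or satisfy $|A_L(f)\cap\overline U|<1/j$. This set is open.

To see that it is dense, take $f$ outside it. The map $f$ has only countably many hyperbolic periodic orbits, so there is a countable family of trellises such that every trellis is contained in one of them. Hence $|U\cap\Lambda(f,\widehat T)|>0$ for some $T$. Corollary \ref{closing} gives maps in $\mathcal G(U,L,j)$ arbitrarily near $f$.

Let $f$ lie in all the sets $\mathcal G(U,L,j)$. The complement of the closure of its periodic points is a countable union of such discs $U$. Each of them meets every $A_L(f)$ in a null set. \qed

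\subsection{Proof of Theorem \ref{henon}}
Put $a=2+2\sqrt{1+k}>2$. In the coordinates $u=a/2-x$ and $v=a/2-y$, the H\'enon map is
\[
f(u,v)=(v,\psi(v)-u),\qquad \psi(v)=av-v^2 .
\]
Its orbits are the sequences $(u_n,u_{n+1})$ with $u_{n+1}+u_{n-1}=\psi(u_n)$. The origin is a saddle, and the reflection $(u,v)\mapsto(v,u)$ conjugates $f$ to $f^{-1}$.

We show that for $g$ near $f$, every bounded orbit is trapped in one zone. For $f$ itself, this is the resonance zone used by Meiss \cite{Meiss} to compute the area of the bounded orbits.

\subsubsection{Escaping orbits}
Suppose that $|g-f|<1$ everywhere. The second coordinates of an orbit of $g$ satisfy $|v_{n+1}+v_{n-1}-\psi(v_n)|\le2$. So there is $R$ such that
\[
|v_{n+1}|+|v_{n-1}|\ge2|v_n|+1\qquad\text{whenever }|v_n|\ge R .
\]
Hence each half-orbit is bounded or tends to infinity, and all bounded orbits lie in a fixed square. By Poincar\'e recurrence, almost every point with one bounded half-orbit has a bounded orbit. So it suffices to trap the bounded orbits in a zone and apply Theorem \ref{generic}.

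\subsubsection{The unstable manifold}
Near the origin, the unstable manifold of $f$ is a graph $v=\gamma(u)$ with
\begin{equation}\label{graph}
\gamma=\psi-\gamma^{-1},\qquad \gamma'(0)>1 .
\end{equation}
Differentiating twice shows that $\gamma''(0)<0$.

Suppose that $\gamma$ is increasing and concave on $[0,s]$. Then $\gamma(s)>s$, since otherwise the graph would contain a second fixed point. So \eqref{graph} extends $\gamma$ to $[0,\gamma(s)]$, with $\gamma''\le-2$.

Repeating this step, we reach a point $b>0$ with $\gamma'(b)=0$. Indeed, if we did not, the graph would converge to the other fixed point $(a-2,a-2)$. Its limiting slope $\ell>0$ would satisfy $\ell+1/\ell=4-a<2$, which is impossible.

Let $b_1=\gamma(b)>b$. From now on, $\gamma^{-1}$ denotes the inverse of $\gamma|_{[0,b]}$. Then $\gamma$ is strictly concave on $[0,b_1]$, and $\gamma(b_1)<b_1$. So there is a unique $r\in(b,b_1)$ with $\gamma(r)=r$. Let $N_0$ be the union of the set
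\[
\{0\le u\le r,\ u\le v\le\gamma(u)\}
\]
and its reflection. It is a closed disc, bounded by one unstable arc and one stable arc.

\subsubsection{Bounded orbits of $f$ lie in $N_0$}
A bounded orbit has all $u_n\ge0$. Indeed, $u_*=\inf u_n$ satisfies $2u_*\le\psi(u_*)$, which fails if $u_*<0$.

Let $\mathcal E=\{0\le u\le b_1,\ v>\gamma(u)\}$. Suppose that a bounded orbit has $(u_0,u_1)\in\mathcal E$. By \eqref{graph}, we have $0\le u_{-1}<\gamma^{-1}(u_0)$, so $(u_{-1},u_0)\in\mathcal E$. By induction, the backward orbit stays in $\mathcal E$ and converges to the origin. It must then enter the local unstable manifold, which is disjoint from $\mathcal E$. This contradiction shows that bounded orbits avoid $\mathcal E$.

Now suppose that a bounded orbit has a point outside $N_0$. After reflecting, we may assume that $u_0\le u_1$ at this point. If $u_0\le b_1$, the point is in $\mathcal E$, which is impossible. So $u_0>b_1$.

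We have $\psi(b_1)=\gamma(b_1)+b<2b_1$. Hence $\psi(u)-2u$ is at most a negative constant for $u\ge b_1$. So $u_{-n}$ decreases by a definite amount at each step, until $u_{-n}\le b_1<u_{-n+1}$. This point is in $\mathcal E$, again a contradiction.

\subsubsection{Nearby maps}
The stable and unstable curves of $f$ through $(r,r)$ are analytic, transverse to the diagonal, and mirror images of each other. They do not coincide, because polynomial automorphisms have no saddle connections \cite{Ushiki}. So they cross at $(r,r)$.

Extend the two boundary arcs of $N_0$ slightly at both ends, to obtain a trellis $T$. For $g$ which is $C^1$-close to $f$ on a large disc, let $T_g=T^s_g\cup T_g^u$ be its continuation. The crossing persists, so $T_g$ contains a loop close to $\partial N_0$. Thus $\widehat T_g$ contains any prescribed compact subset of the interior of $N_0$, once $g$ is close enough to $f$. By compactness, the bounded orbits of $g$ lie in any prescribed neighborhood of $N_0$.

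Suppose that a point $z$ of a bounded orbit of $g$ is not in $\widehat T_g$. Then $z$ is close to $\partial N_0$. We claim that $z$ lies just on the outer side of $T^u_g$ or of $T^s_g$. Otherwise, a short segment pointing inwards would join $z$ to the compact subset above without crossing $T_g$. At the two corners, we take this segment parallel to the diagonal.

Say that $z$ lies just on the outer side of $T_g^u$; the other case is symmetric. Its backward orbit follows $T^u_g$ towards the saddle, staying on the same side. It then leaves along the branch of the stable manifold on which $u<0$. So it reaches a definite distance from $N_0\subset\{u\ge0\}$, which is a contradiction.

Hence every bounded orbit of $g$ lies in $\Lambda(g,\widehat T_g)$. The conditions imposed on $g$ define a neighborhood $\mathcal U$ of $f$ in the strong topology, and Theorem \ref{generic} completes the proof. \qed

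\end{document}
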